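\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\numberwithin{equation}{section}
\allowdisplaybreaks
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\e}{\varepsilon}
\newcommand{\pa}{\partial}
\newcommand{\R}{\mathbb R}
\newcommand{\ii}{\mathrm i}
\newcommand{\bu}{\mathbf u}
\newcommand{\bw}{\mathbf w}
\newcommand{\cU}{\mathcal U}
\newcommand{\dv}{\operatorname{div}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}

\title[Instability of the compressible Blasius layer]{Order one instability of the compressible Blasius boundary layer at every Mach number}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the Navier-Stokes-Fourier system for an ideal gas along an insulated flat plate as the viscosity $\nu$ tends to zero. We prove that the Blasius boundary layer is nonlinearly unstable at order one in $L^\infty$, at every Mach number. For the parallel layer, we construct exact solutions that leave the laminar state and develop normal velocity and back flow of size independent of $\nu$. For the layer that thickens along the plate, initial perturbations of size $\exp(-\nu^{-b})$, with any $b<\frac12$, destroy the Prandtl approximation in a time tending to zero. In both cases the forces are those of the laminar flow and are not perturbed. The results hold in dimension three, in dimension two for Mach numbers $m\le1$, and in dimension two for all $m$ when the Prandtl number is one and $\gamma\ge\frac43$. The proof combines a rigorous form of the Lees-Lin criterion with a maximal regularity estimate in semi-Lagrangian coordinates that is uniform in $\nu$.
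\end{abstract}

\maketitle

\section{Introduction}

This paper deals with the nonlinear stability of the laminar flow of a heat-conducting gas along an insulated flat plate at high Reynolds number. For $x\in\R^{d-1}$, $y>0$ and $d=2,3$, the density $\rho$, velocity $\bu=(u,v)$ and temperature $\theta$ obey the Navier-Stokes-Fourier system
\begin{equation}\label{NSF}
\left\{\begin{aligned}
&\pa_t\rho+\dv(\rho\bu)=0,\\
&\rho(\pa_t+\bu\cdot\nabla)\bu+\nabla p=\nu\dv\mathbb S+\mathbf F,\\
&c_v\rho(\pa_t+\bu\cdot\nabla)\theta+p\dv\bu=\nu\dv(\kappa(\theta)\nabla\theta)+\nu\,\mathbb S:\nabla\bu+Q,\\
&\bu|_{y=0}=0,\qquad \pa_y\theta|_{y=0}=0.
\end{aligned}\right.
\end{equation}
Here $\mathbb S=\mu(\theta)(\nabla\bu+\nabla\bu^T)+\tilde\mu(\theta)\dv\bu\, I$ and
\[
p=p_s\rho\theta,\qquad p_s=\frac1{\gamma m^2},\qquad c_v=\frac{p_s}{\gamma-1},
\]
where $\gamma>1$ is the adiabatic exponent and $m>0$ is the Mach number. The functions $\mu,\tilde\mu,\kappa$ are real analytic on $(0,\infty)$, with $\mu,\kappa>0$ and $\mu+\tilde\mu\ge0$. We write $\cU=(\rho,\bu,\theta)$.

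The basic laminar flow is the compressible Blasius layer \cite{Sch}. Take Chapman's law $\mu=\theta$, $\kappa=\gamma c_v\theta/\mathrm{Pr}$, with Prandtl number $\mathrm{Pr}>0$. Let $f$ be the Blasius function,
\[
f'''+\tfrac12ff''=0,\qquad f(0)=f'(0)=0,\qquad f'(\infty)=1,
\]
and let $\Theta$ be given by $\Theta(\infty)=1$ and
\begin{equation}\label{Theta}
\Theta'(\xi)=-\mathrm{Pr}\,(\gamma-1)m^2f''(\xi)^{\mathrm{Pr}}\int_0^\xi (f'')^{2-\mathrm{Pr}}.
\end{equation}
The \emph{Blasius profile} is $(U_s,T_s)(Y)=(f',\Theta)(\xi)$, where $Y=\int_0^\xi\Theta$. With the leading edge at $x_1=-1$, the corresponding solution of the steady Prandtl system is
\begin{equation}\label{Blasius}
u=U_s(Y)e_1,\quad \theta=\frac1\rho=T_s(Y),\quad v=\frac{\sqrt\nu\,(Yf'-\Theta f)}{2\sqrt{1+x_1}},\quad Y=\frac y{\sqrt{\nu(1+x_1)}}.
\end{equation}
It solves \eqref{NSF} with forces $\mathbf F,Q$ of size $O(\sqrt\nu)$. The question behind the theory of boundary layer transition is whether very small disturbances can carry this flow a finite distance away from the laminar state.

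For incompressible fluids, the Prandtl expansion has been justified for analytic data \cite{SC} and for steady flows near Blasius \cite{GI,IM}. Grenier \cite{Gre} showed that shear layers which are unstable for the Euler equations amplify perturbations up to size $\nu^{1/4}$. Beyond that size, a viscous sublayer defeats the energy method. Grenier and Nguyen \cite{GN} reached size one for such parallel layers, allowing an additional force of size $\nu^N$. The incompressible Blasius profile is stable for the Euler equations. Its instability comes from the Tollmien-Schlichting (T-S) waves, constructed by Grenier, Guo and Nguyen \cite{GGN}. In dimension two, the nonlinear results in \cite{GN2} reach only a power of $\nu$, and saturation at a power of $\nu$ is conjectured in \cite{BG}.

For compressible boundary layers, the instability theorems we know of are linear and concern parallel flows. Yang and Zhang \cite{YZ} constructed T-S waves for the isentropic system with $m<1/\sqrt3$. Masmoudi, Wang, Wu and Zhang \cite{MWWZ1} covered all $m<1$, including the Blasius velocity profile and spatial modes. In \cite{MWWZ2} they constructed Mack's acoustic modes for the inviscid equation at sufficiently large supersonic Mach numbers. Free shear layers are treated in \cite{WWWZ}. In the physical literature, Lees and Lin \cite{LL} argued that a zero of $(\rho_sU_s')'$, called a generalized inflection point, produces an inviscid instability. Frictional heating creates such a point over an insulated plate, and the resulting modes were computed by Mack \cite{Mack}. The isentropic model does not contain this effect. We prove that it leads to a nonlinear instability of order one.

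Let $S_\ell=\{Y\in\mathbb C:\operatorname{dist}(Y,\R_+)<\ell\}$. We consider profiles that are real on $\R_+$, holomorphic on some $S_{\ell_0}$, and satisfy
\begin{equation}\label{SA}
U_s(0)=T_s'(0)=0,\qquad \inf_{\R_+}T_s>0,\qquad |U_s-1|+|T_s-1|\le Ce^{-\ell_0\Re Y}\ \text{ on }S_{\ell_0}.
\end{equation}
We put $\rho_s=1/T_s$. The profile is called \emph{inviscidly unstable} if, for some $\Re\lambda>0$ and $k\in\R^{d-1}$, the Rayleigh type system
\begin{equation}\label{Ray}
P'=-\rho_s\Lambda^2\zeta,\qquad \zeta'=-\Big(m^2+\frac{|k|^2}{\rho_s\Lambda^2}\Big)P,\qquad \zeta(0)=0,
\end{equation}
with $\Lambda=\lambda+\ii k_1U_s$, has a nonzero bounded solution on $\R_+$. Here $P$ is the pressure and $\zeta$ the normal displacement.

A \emph{Prandtl layer} with this profile is a family of solutions of \eqref{NSF} of the form
\[
\cU^\nu=(\rho^B,u^B,\sqrt\nu\,v^B,\theta^B)(t,x,y/\sqrt\nu),
\]
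with forces that are also functions of $(t,x,y/\sqrt\nu)$. The forces may be zero. We require that these functions, which may depend on $\nu$, be holomorphic and bounded uniformly in $\nu$ on $\{|t|,|x|<\ell_0\}\times S_{\ell_0}$. We also require that
\[
(\rho^B,u^B,\theta^B)(0,0,\cdot)\to(\rho_s,U_se_1,T_s)\quad\text{uniformly on }S_{\ell_0}\text{ as }\nu\to0.
\]
One example is the \emph{parallel layer} $\cU_s^\nu=(\rho_s,U_se_1,0,T_s)(y/\sqrt\nu)$, sustained as usual by $\mathbf F=-(\mu U_s')'e_1$ and $Q=-(\kappa T_s')'-\mu(U_s')^2$.

Let $\Omega=\{|x|<\ell_0,\ 0<y<\ell_0\}$. By a strong solution on $I\times\Omega$ we mean a bounded solution of \eqref{NSF} with $\rho\in H^1(I\times\Omega)$ and $\bu,\theta\in H^1(I;L^2)\cap L^2(I;H^2)$. No condition is imposed on $\pa\Omega\setminus\{y=0\}$.

We now state the main results.

\begin{theorem}\label{thm:main}
Let $m>0$, and let $(U_s,T_s)$ satisfy \eqref{SA} and be inviscidly unstable. There are constants $\delta_0,\sigma_0,a>0$, independent of $\nu$, such that the following holds for all small $\nu$.
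\begin{enumerate}
\item The system \eqref{NSF}, with the forces of the parallel layer, has a smooth solution $\cU$ on $t\le0$, periodic in $x$, such that for every $j\ge0$
\[
|\pa_{t,x,y}^j(\cU-\cU_s^\nu)|\le C_j\nu^{-C_j}e^{(\sigma_0t-ay)/\sqrt\nu},
\]
while at time $t=0$
\[
\sup|v|\ge\delta_0,\qquad \inf u_1\le-\delta_0.
\]
\item Let $\cU^\nu$ be any Prandtl layer with this profile, and let $0<b<\frac12$. There are times $T_\nu\to0$ and smooth data $\cU_{in}$, satisfying the conditions on $y=0$, with
\[
\|\cU_{in}-\cU^\nu(-T_\nu)\|_{H^j(\Omega)}\le \exp(-\nu^{-b})\qquad\text{for every }j\text{ and }\nu\le\nu_j,
\]
such that every strong solution on $[-T_\nu,0]\times\Omega$ with the same forces as $\cU^\nu$ and with $\cU(-T_\nu)=\cU_{in}$ satisfies
\[
\|\cU-\cU^\nu\|_{L^\infty([-T_\nu,0]\times\Omega)}\ge\delta_0 .
\]
\end{enumerate}
\end{theorem}

\begin{theorem}\label{thm:LL}
\begin{enumerate}
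\item Assume \eqref{SA}, $U_s'>0$ and $T_s\ge1$, and suppose that $(\rho_sU_s')'$ changes sign at some $Y_s>0$. Then the profile is inviscidly unstable if $d=3$, or if $d=2$ and $U_s(Y_s)>1-1/m$.
\item The Blasius profile satisfies \eqref{SA}, and \eqref{Blasius} is a Prandtl layer with this profile. It is inviscidly unstable, so that Theorem \ref{thm:main} applies, in each of the following cases:
\begin{itemize}
\item $d=3$, for all $m>0$, $\mathrm{Pr}>0$ and $\gamma>1$;
\item $d=2$ and $0<m\le1$, for all $\mathrm{Pr}>0$ and $\gamma>1$;
\item $d=2$, $\mathrm{Pr}=1$ and $\gamma\ge\frac43$, for all $m>0$.
\end{itemize}
\end{enumerate}
\end{theorem}

Several comments are in order.
\begin{enumerate}
\item Starting the solution of Theorem \ref{thm:main}(1) at an early time gives initial perturbations as small as we please in every Sobolev space. Size $\nu^N$ corresponds to a time $O(\sqrt\nu|\log\nu|)$. The Prandtl ansatz predicts $v=O(\sqrt\nu)$ and, for the Blasius profile, $u_1>0$. Both predictions fail by an amount independent of $\nu$.

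\item Theorem \ref{thm:main}(2) uses no parallel flow approximation. For a steady layer the time interval can of course be shifted to $[0,T_\nu]$. The statement excludes a strong solution that stays close to the laminar flow. It does not assert that the solution remains strong up to $t=0$.

\item In contrast with \cite{GN}, no force is added to that of the laminar flow. For \eqref{Blasius} that force is $O(\sqrt\nu)$. We do not construct an unforced steady solution near \eqref{Blasius}, but the theorem applies to any such solution that is a Prandtl layer in the above sense.

\item The growth rate is of order $\nu^{-1/2}$, against $\nu^{-1/4}$ for the T-S waves of \cite{YZ,MWWZ1}. Thus for a heat-conducting gas the dominant instability at very high Reynolds number is inviscid, even in the subsonic regime. The constant $\delta_0$ depends on $m$, and we say nothing about the incompressible Blasius layer.

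\item The same proof applies to an isothermal wall, with the Neumann condition on $\theta$ replaced by the Dirichlet condition throughout.
\end{enumerate}

\section{Sketch of the proof}

In section 3 we prove Theorem \ref{thm:LL}. The classical route is to perturb a neutral mode, as in \cite{LL} and, rigorously for incompressible flows, in \cite{Lin}. We use instead a sign argument on a rectangle in the plane of phase speed and wave number. It needs no nondegeneracy, and it allows the relative flow to be supersonic near the wall.

For the nonlinear problem we follow \cite{GN} in seeking a series in growing exponentials $e^{\lambda t+\ii k\cdot x}$. All frequencies in such a series lie in a cone
\begin{equation}\label{cone}
\mathcal K(C)=\{(\lambda,k):\ |\lambda|+|k|\le C\Re\lambda\}.
\end{equation}
On this cone the resolvent gains one derivative in $(t,x)$. It does not gain a derivative in $y$ uniformly in $\nu$, so the term $v\pa_y$ is the obstacle. We remove this term by using a material label as the normal coordinate. Such semi-Lagrangian coordinates are classical for long waves \cite{Zak}. In them, the linearized operator is an isomorphism between two spaces on which the full nonlinear operator is analytic, uniformly in $\nu$ (sections 4 and 5). The effective viscous flux \cite{Hoff} is used to control the pressure in $L^\infty$. A single Picard iteration then produces a solution of order one, including its viscous and thermal sublayers.

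The unstable eigenvalue $\lambda_*$ need not be simple, and it varies along the plate. To avoid following it, we replace $e^{\lambda_*t}$ by the average of $e^{\lambda_jt}$ over $N$ equally spaced points $\lambda_j$ of a small circle around $\lambda_*$. The two functions differ by $O(2^{-N})$ for $t\le0$, but the second contains no resonant frequency.

For the parallel layer we let $N\to\infty$. For a general layer the iteration loses derivatives in the slow variables. Working in a Gevrey class, as in Neishtadt's averaging method \cite{Nei}, we can still take $N=\nu^{-b'}$ for any $b'<\frac12$. The error is then so small that it survives the factor $\exp(C\nu^{-1/4})$ which the sublayer costs in the relative entropy method \cite{Daf,FN}. This is done in section 6.

\section{The Rayleigh type equation}

\subsection{The Lees-Lin criterion}

We prove Theorem \ref{thm:LL}(1). Let $c_s=U_s(Y_s)\in(0,1)$. Fix the direction of $k$, with $k_1>0$, so that $\tilde m=mk_1/|k|$ satisfies $\tilde m(1-c_s)<1$. This is possible under either hypothesis. Put $\alpha=|k|$ and $\lambda=-\ii k_1c$, and rename $(k_1/\alpha)^2\zeta$ as $\zeta$. Then \eqref{Ray} becomes
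\begin{equation}\label{Ray2}
P'=\alpha^2q\,\zeta,\qquad \zeta'=(q^{-1}-\tilde m^2)P,\qquad q=\rho_s(U_s-c)^2 .
\end{equation}
We look for a decaying solution with $\zeta(0)=0$ and $\Im c>0$.

\smallskip\noindent\textbf{Step 1. Continuation to real $c$.}
For $c$ near $c_s$ and $\alpha>0$, let $(P,\zeta)$ be the solution with $P\sim \exp(-\alpha(1-\tilde m^2(1-c)^2)^{1/2}Y)$ at infinity. Continue it to $Y=0$ along the real axis, avoiding $Y_s$ by a small fixed half circle in the lower half plane. Then
\[
Z(c,\alpha)=\overline{P(0)}\,\zeta(0)
\]
is continuous. If $\Im c>0$, the nearby root $Y_c$ of $U_s=c$ lies in the upper half plane, so the continuation agrees with the one along the real axis.

\smallskip\noindent\textbf{Step 2. The imaginary part of $Z$.}
Let $c$ be real and $z=Y-Y_c$. Then $q=q_2z^2(1+a_cz+O(z^2))$, where $q_2>0$ and $a_c=(\rho_sU_s')'/(\rho_sU_s')$ at $Y_c$. The Frobenius method gives the basis of solutions $\Phi_1$ and $\Phi_2-q_2^{-1}a_c\Phi_1\log z$, where
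\[
\Phi_1=\big(O(\alpha^2z^3),\,1+O(z^2)\big),\qquad \Phi_2=\big(1+O(\alpha^2z^2),\,-(q_2z)^{-1}+O(z)\big).
\]
Both $\Phi_1$ and $\Phi_2$ are real, meromorphic in $z$, and analytic in $\alpha^2$, including at $\alpha=0$.

Since $\rho_s\le1$, we have $\tilde m^2q<1$ on $(Y_c,\infty)$. There our solution is real and
\[
(P\zeta)'=\alpha^2q\zeta^2+(q^{-1}-\tilde m^2)P^2>0,\qquad\text{so that}\quad P\zeta<0.
\]
It follows that $P(Y_c)\ne0$. Otherwise the solution would be a multiple of $\Phi_1$, and the increasing function $P\zeta$ would vanish at both $Y_c$ and $\infty$. For $z<0$ we have $\log z=\log|z|-\ii\pi$, and $\Im(\bar P\zeta)$ is constant on $[0,Y_c)$. Letting $z\uparrow0$, we find
\begin{equation}\label{ImZ}
\Im Z(c,\alpha)=\pi q_2^{-1}a_cP(Y_c)^2 .
\end{equation}

\smallskip\noindent\textbf{Step 3. The real part of $Z$.}
Let $c=c_s$. Then $a_c=0$, so the solution is real and single valued around $Y_s$. We divide it by $P(Y_s)$, which does not change the sign of $Z$, and write it as $\Phi_2+B\Phi_1$.

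On $[Y_s+1,\infty)$, the positive function $R=-\alpha\zeta/P$ solves $R'=\alpha(qR^2-q^{-1}+\tilde m^2)$, and it tends to the equilibrium of this equation at infinity. Hence it stays between the infimum and the supremum of $q^{-1}(1-\tilde m^2q)^{1/2}$, which are positive and finite. Evaluating at $Y_s+1$ gives $B=-\alpha^{-1}R(Y_s+1)(1+O(\alpha))$ as $\alpha\to0$. So for some small $\alpha_-$ we have $P>0$ on $[0,Y_s]$ and $\zeta(0)<0$.

As $\alpha\to\infty$, put $z=\alpha(Y-Y_s)$ and $\hat\zeta=q_2\zeta/\alpha$. Locally uniformly on $\mathbb C\setminus\{0\}$, the system converges to
\[
P_z=z^2\hat\zeta,\qquad \hat\zeta_z=z^{-2}P,
\]
whose solutions are spanned by $e^{\mp z}(1\pm z,-1/z)$. Normalize $(P,\hat\zeta)$ to have length one at $z=1$. Any limit satisfies $P\hat\zeta\le0$ for $z>0$, so its first component is a nonzero multiple of $(1+z)e^{-z}$. Thus, for large $\alpha$, $P$ has a zero in $(0,Y_s)$.

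Let $\alpha_*>\alpha_-$ be the first value at which $P$ has a zero in $[0,Y_s]$. For this value $P\ge0$ and $P(Y_s)=1$. An interior zero would be a zero of both $P$ and $\zeta$, which is impossible. Hence $P(0)=0$ and $\zeta(0)>0$. Taking $\alpha_+$ slightly below $\alpha_*$, we obtain
\[
Z(c_s,\alpha_-)<0<Z(c_s,\alpha_+),\qquad P(0)\neq0\ \text{ for }\alpha\in[\alpha_-,\alpha_+].
\]

\smallskip\noindent\textbf{Step 4. Conclusion.}
Consider the rectangle $|c-c_s|\le h$, $\alpha_-\le\alpha\le\alpha_+$, with $c$ real and $h$ small. On it $P(0)\neq0$, and $\Re Z$ has strictly opposite signs on the sides $\alpha=\alpha_\pm$. By \eqref{ImZ}, $\Im Z$ has strictly opposite signs on the sides $c=c_s\pm h$. These properties persist when $c$ is replaced by $c+\ii h'$ with small $h'>0$. The Poincar\'e-Miranda theorem then gives a zero of $Z$, and hence of $\zeta(0)$, with $\Im c=h'$. \qed

\subsection{The Blasius profile}

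We prove Theorem \ref{thm:LL}(2). The analyticity statements are checked in Appendix A. We have $f''>0$, and $\Theta\ge1$ by \eqref{Theta}. Moreover $\rho_sU_s'=f''/\Theta^2$, whose logarithmic derivative in $\xi$ is $-f/2-2\Theta'/\Theta$. This is positive for small $\xi>0$, since $f=O(\xi^2)$ and $\Theta''(0)<0$. On the other hand, $f''/\Theta^2\to0$ at infinity. So $(\rho_sU_s')'$ changes sign beyond any point at which it is positive. This settles the cases $d=3$ and $m\le1$.

Let $\mathrm{Pr}=1$, $\gamma\ge\frac43$ and $m>1$. It suffices to show that $f''/\Theta^2$ has positive derivative where $f'=1-1/m$. Write $f''=g(U)$ with $U=f'$. Then
\[
g''=-\frac U{2g},\qquad g'(0)=g(1)=0,\qquad \Theta=1+\frac{\gamma-1}2m^2(1-U^2).
\]
Since $g$ is decreasing, the function $-g'(U)/U^2=\int_0^1\frac{s\,ds}{2g(sU)}$ is increasing. Therefore
\[
g(U)=-\int_U^1g'\ge-\frac{g'(U)}{U^2}\cdot\frac{1-U^3}3 .
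\]
At $U=1-1/m$, using $\frac1{\gamma-1}\le3$, we get
\begin{align*}
\frac d{dU}\log\frac g{\Theta^2}&=\frac{g'}g+\frac{2U}{\frac{(1-U)^2}{\gamma-1}+\frac{1-U^2}2}
\ge-\frac{3U^2}{1-U^3}+\frac{4U}{(1-U)(7-5U)}\\
&=\frac{U(19U^2-17U+4)}{(1-U^3)(7-5U)}>0,
\end{align*}
because $17^2<16\cdot19$. \qed

\subsection{Choice of the unstable mode}

From now on the profile is as in Theorem \ref{thm:main}, and $n=\Re\lambda$. For $n>0$, the limit of \eqref{Ray} at infinity has exponents $\pm(|k|^2+m^2(\lambda+\ii k_1)^2)^{1/2}$, which have nonzero real part. So the bounded solutions of the two differential equations are the multiples of one exponentially decaying solution, continuous in $(\lambda,k)$ and holomorphic in $\lambda$. The set $\mathfrak E$ of pairs $(\lambda,k)$ for which \eqref{Ray} has a nonzero bounded solution is thus closed in $\{n>0\}$.

For such a solution, put $v=\Lambda\zeta$ and $u=-\ii kP/(\rho_s\Lambda)$. Then $m^2\Lambda P+\ii k\cdot u+v'=\ii k_1U_s'\zeta$ and $\rho_s\Lambda v+P'=0$, whence
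\[
n\int_0^\infty\big(m^2|P|^2+\rho_s|u|^2+\rho_s|v|^2\big)=\Re\int_0^\infty \ii k_1U_s'\zeta\bar P .
\]
Since $|\zeta|\le|v|/n$, this gives $n^2\le C|k_1|$ on $\mathfrak E$. In particular $k_1\ne0$, the eigenvalues are isolated for fixed $k$, and $n$ is bounded on $\mathfrak E\cap\mathcal K(C)$ for each $C$.

Fix a cone $\mathcal K(C_0)$ meeting $\mathfrak E$, and choose $(\lambda_*,k_*)\in\mathfrak E\cap\mathcal K(C_0)$ with $\sigma=\Re\lambda_*$ maximal. By compactness, there is $C_1>C_0$ such that $\mathcal K(C_1)\cap\{n\ge\frac32\sigma\}$ does not meet $\mathfrak E$. Let $\Gamma$ be a circle with center $\lambda_*$ and radius $\ell_2\le\sigma/4$, so small that $\Gamma\times\{k_*\}\subset\mathcal K(C_1)\setminus\mathfrak E$. Define
\begin{equation}\label{Sigma}
\Sigma=(\Gamma\times\{k_*\})\cup(\bar\Gamma\times\{-k_*\})\cup\big(\mathcal K(C_1)\cap\{n\ge\tfrac32\sigma\}\big),
\end{equation}
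where the bar denotes complex conjugation. This set is closed, stable under addition, and disjoint from $\mathfrak E$. On it,
\begin{equation}\label{freq}
n\ge\sigma/2,\qquad |\lambda|+|k|\le C_1n .
\end{equation}

\section{The linearized system}

\subsection{Semi-Lagrangian coordinates}

Let $\e=\sqrt\nu$, and divide $t,x,y$ by $\e$. In \eqref{NSF}, this replaces $\nu$ by $\e$ and the forces by $\e(\mathbf F,Q)(\e t,\e x,y)$. We use these variables from now on.

We write $y=\eta+\zeta(t,x,\eta)$, where the label $\eta\ge0$ is constant along particle paths. A prime denotes $\pa_\eta$. The unknown is $W=(r,u,s,\zeta)$, where the density, temperature and tangential velocity are
\[
\rho=\rho_s(\eta)e^r,\qquad\theta=T_s(\eta)e^s,\qquad U_s(\eta)e_1+u .
\]
Thus $p=p_se^{r+s}$. With $J=1+\zeta'$, the material derivative and the Eulerian gradient are
\[
D=\pa_t+(U_se_1+u)\cdot\nabla_x,\qquad \nabla^\zeta=(\nabla_x-J^{-1}\nabla_x\zeta\,\pa_\eta,\ J^{-1}\pa_\eta).
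\]
The normal velocity is $v=D\zeta$, and the divergence of the velocity is
\[
\mathfrak d=\nabla_x\cdot u+J^{-1}D\zeta'.
\]
As long as $|\zeta'|\le\frac12$, the system \eqref{NSF} is equivalent to $\mathcal E(W)=0$, where
\begin{equation}\label{E}
\begin{aligned}
\mathcal E_1&=Dr+\mathfrak d,\\
\mathcal E_2&=\rho D(u,v)+p\nabla^\zeta(r+s)-\e\dv^\zeta\mathbb S-\e\mathbf F,\\
\mathcal E_3&=p\Big(\frac{Ds}{\gamma-1}+\mathfrak d\Big)-\e\dv^\zeta(\kappa\nabla^\zeta\theta)-\e\,\mathbb S:\nabla^\zeta\bu-\e Q,
\end{aligned}
\end{equation}
together with
\begin{equation}\label{BC}
u=0,\qquad\zeta=0,\qquad s'=0\qquad\text{at }\eta=0 .
\end{equation}

We linearize at $W=0$ on the frequency $(\lambda,k)$ and keep only the principal viscous terms. Put
\[
\nabla_k=(\ii k,\pa_\eta),\quad v=\Lambda\zeta,\quad\bw=(u,v),\quad P=p_s(r+s),\quad\mathfrak d=\ii k\cdot u+\Lambda\zeta',
\]
and $\mu_1=\mu(T_s)$, $\mu_2=(\mu+\tilde\mu)(T_s)$, $\mu_3=\kappa(T_s)T_s$. The resulting operator is
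\begin{equation}\label{L}
LW=\begin{pmatrix}\Lambda r+\mathfrak d\\
\rho_s\Lambda\bw+\nabla_kP-\e(\mu_1\Delta_k\bw+\mu_2\nabla_k\dv_k\bw)\\
p_s\big(\frac{\Lambda s}{\gamma-1}+\mathfrak d\big)-\e\mu_3\Delta_ks\end{pmatrix}.
\end{equation}
We denote by $L^0=L^0(\lambda,k)$ the same operator with $\e=0$. The equation $L^0W=0$ says that $s=(\gamma-1)r$, $u=-\ii kP/(\rho_s\Lambda)$, and that $(P,\zeta)$ solves the differential equations in \eqref{Ray}. We fix a nonzero solution $W_*$ at $(\lambda_*,k_*)$ with $\zeta_*(0)=0$. It decays exponentially with all its derivatives.

Let $\|\cdot\|$ be the norm of $L^\infty(\R_+)$, and set
\[
n_\e=n+\e|k|^2,\qquad\omega=(\e/n)^{1/2}+\e .
\]
We use the following norms, which depend on the frequency:
\begin{align*}
\|f\|_A&=\|f\|,\qquad \|f\|_H=\|f\|+\sqrt\e\,\|\nabla_kf\|,\qquad\|f\|_G=\|f\|+\omega\|f'\|,\\
\|f\|_V&=n_\e\|f\|+(\e n_\e)^{1/2}\|f'\|+\e\|f''\|,\\
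\|W\|_X&=n\|r\|_G+\|(r+s)'\|+\|(u,s)\|_V+n\|\zeta\|_V+n\|\zeta'\|_G .
\end{align*}
The middle term of $\|f\|_V$ is controlled by the other two. We put $Y=G\times A\times A$, and we let $X_0\subset X$ be the subspace defined by \eqref{BC}. Under \eqref{freq}, all derivatives of $\Lambda/n$ and $n/\Lambda$ are bounded. Hence the last two terms of $\|W\|_X$ may be replaced by $\|v\|_V+\|v'\|_G$. We also record that
\begin{equation}\label{emb}
\begin{gathered}
\sqrt n\,\|f\|_G+\|kf\|_G+\|f\|_H+(\e n)^{1/2}\|\nabla_kf\|+\e\|\nabla_k^2f\|\le C\|f\|_V,\\
\|f\|_H\le Cn\|f\|_G .
\end{gathered}
\end{equation}
Throughout this section $\e$ is small, \eqref{freq} holds, and constants are independent of $\e,\lambda,k$.

\subsection{The parabolic equations}

\begin{lemma}\label{lem:par}
Let $\mathfrak p(\eta)$ satisfy $\Re\mathfrak p\ge cn$ and $|\mathfrak p|\le Cn$. If $\bw\in W^{2,\infty}$, $\bw(0)=0$ and
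\[
\mathfrak p\bw-\e(\mu_1\Delta_k\bw+\mu_2\nabla_k\dv_k\bw)=F,
\]
then $\|\bw\|_V\le C\|F\|$. The same holds for $\mathfrak pw-\e\mu_i\Delta_kw=F$, $i=1,3$, with either the Dirichlet or the Neumann condition.
\end{lemma}

\begin{proof}
Let $l=(\e/n_\e)^{1/2}$ and $\phi=e^{-c'|\eta-\eta_0|/l}$. Multiply the equation by $\phi^2\bar\bw$, integrate, and take real parts. The terms containing $\phi'$ are absorbed if $c'$ is small, and those containing $\mu_i'$ are absorbed if $\e$ is small. We obtain
\[
n_\e\|\phi\bw\|_{L^2}^2+\e\|\phi\bw'\|_{L^2}^2\le Cl\,n_\e^{-1}\|F\|^2 .
\]
Hence $|\bw(\eta_0)|^2\le Cl^{-1}\|\phi\bw\|^2_{L^2}+Cl\|\phi\bw'\|^2_{L^2}\le Cn_\e^{-2}\|F\|^2$. The equation and interpolation give the bounds on $\bw'$ and $\bw''$. The scalar case is identical.
\end{proof}

\subsection{The acoustic part}

Since $\mathfrak d=\dv_k\bw-\ii k_1U_s'\zeta$, we can write
\[
L=L^\flat+K,\qquad KW=-\ii k_1U_s'\zeta\,(1,0,p_s),
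\]
where $L^\flat$ is given by \eqref{L} with $\dv_k\bw$ in place of $\mathfrak d$.

\begin{proposition}\label{pro:flat}
The operator $L^\flat:X_0\to Y$ is invertible, with a uniformly bounded inverse.
\end{proposition}

\begin{proof}
We first prove the estimate. Let $W\in X_0$ and $L^\flat W=(g,F,h)$, with $\|(g,F,h)\|_Y\le1$. Write $\Xi=\dv_k\bw$, and let $N_0$ be a large constant.

\smallskip\noindent\textbf{Case 1. $\e n\ge N_0$.}
Lemma \ref{lem:par} gives
\[
\|(\bw,s)\|_V\le C\big(1+\|\nabla_k(r,\bw,s)\|\big).
\]
Here $\e\le\omega\le2\e$. The equation $\Lambda r=g-\Xi$ yields
\[
n\|r\|\le1+\|\Xi\|,\qquad n\|r\|_G\le C(1+\|\bw\|_V),\qquad\|r'\|\le(\e n)^{-1}n\|r\|_G .
\]
Together with \eqref{emb}, this shows that $\|\nabla_k(r,\bw,s)\|\le C+CN_0^{-1/2}\|(\bw,s)\|_V$. We fix $N_0$ so that the last term is absorbed. Since $\|v'\|_G\le C\|v\|_V$ in this case, we get $\|W\|_X\le C$.

\smallskip\noindent\textbf{Case 2. $\e n\le N_0$.}
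Now $n_\e\sim n$ and $\omega^{-1}\sim(n/\e)^{1/2}\ge cn$. Let $\phi=e^{-c'n|\eta-\eta_0|}$, and test the three equations with $\phi^2(p_s\bar r,\bar\bw,\bar s)$. The first order terms combine into
\[
\Re\int\phi^2(\bar P\,\Xi+\nabla_kP\cdot\bar\bw)=-\Re\int(\phi^2)'P\bar v .
\]
For small $c'$ and $\e$, this term and the viscous commutators are absorbed. With the notation $\langle f\rangle^2=\sup_{\eta_0}n\int_{\eta_0}^{\eta_0+1/n}|f|^2$, we find
\begin{equation}\label{loc}
n\langle(r,\bw,s)\rangle+(\e n)^{1/2}\langle(\bw',s')\rangle\le C,\qquad\langle\Xi\rangle\le C,
\end{equation}
where the second bound comes from the mass equation. We will use the inequality $\|f\|\le C\langle f\rangle+Cn^{-1}\langle f'\rangle$.

Let $\mu_0=\mu_1+\mu_2$ and $\Pi=P-\e\mu_0\Xi$. The normal momentum equation reads
\begin{equation}\label{flux}
\Pi'=F_d-\rho_s\Lambda v-\e\mu_1(\ii k\cdot u'+|k|^2v)-\e\mu_0'\Xi .
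\end{equation}
By \eqref{loc}, $n\langle\Pi\rangle+\langle\Pi'\rangle\le C$, so $n\|\Pi\|\le C$. Substituting $r=(\Pi+\e\mu_0\Xi)/p_s-s$ in the mass equation gives
\begin{equation}\label{Xi}
\Xi=\frac{g-\Lambda\Pi/p_s+\Lambda s}{1+\e\mu_0\Lambda/p_s}.
\end{equation}
The denominator has modulus at least one. The temperature equation therefore becomes
\[
p_s\Big(\frac\Lambda{\gamma-1}+\frac\Lambda{1+\e\mu_0\Lambda/p_s}\Big)s-\e\mu_3\Delta_ks=O(1).
\]
The second fraction has nonnegative real part, so Lemma \ref{lem:par} gives $\|s\|_V\le C$. Then \eqref{Xi} and the mass equation give $\|\Xi\|+n\|r\|\le C$. Next,
\[
\rho_s\Lambda u-\e\mu_1\Delta_ku=(F_1,\dots,F_{d-1})-\ii kP+\ii\e\mu_2k\,\Xi=O(1),
\]
so $\|u\|_V\le C$. Hence $v'=\Xi-\ii k\cdot u$ is bounded, and $n\|v\|\le C$ by \eqref{loc}. Now \eqref{flux} gives $\|\Pi'\|\le C$. Differentiating \eqref{Xi}, we get
\[
\|\Xi'\|\le C\big(\|g'\|+n\|\Pi'\|+n\|s'\|+1\big)\le C\omega^{-1}.
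\]
Thus $\|\Xi\|_G\le C$. This bounds $n\|r\|_G$, $\|v'\|_G$, $\e\|v''\|$ and $P'=\Pi'+\e(\mu_0\Xi)'$. So $\|W\|_X\le C$.

\smallskip
It remains to prove existence. For compactly supported data, eliminate $r=(g-\Xi)/\Lambda$. The resulting form in $(\bw,s)\in H^1_0\times H^1$ is coercive, since $\Re(1/\Lambda)>0$ and the terms coupling $\bw$ and $s$ are skew. The Lax-Milgram theorem gives a solution. The equations can be solved for the second derivatives, because the coefficient of $v''$ is $-(\e\mu_0+p_s/\Lambda)\neq0$. Hence the solution belongs to $X_0$. General data are reached by truncation, using the estimate just proved.
\end{proof}

\subsection{The full operator}

\begin{proposition}\label{pro:L}
There is $a\in(0,1)$ such that, for small $\e$ and all $(\lambda,k)\in\Sigma$, the operator $L:X_0\to Y$ is invertible and
\begin{equation}\label{res}
\|e^{a\eta}L^{-1}F\|_X\le C\|e^{a\eta}F\|_Y .
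\end{equation}
For $\lambda\in\Gamma$ and $k=k_*$, let $W^\e(\lambda)=L^{-1}L^0W_*$. As $\e\to0$, we have $\zeta^\e\to\zeta_*$ locally uniformly and $u^\e\rightharpoonup u_*$ weakly-$*$ in $L^\infty$, uniformly in $\lambda\in\Gamma$.
\end{proposition}

\begin{proof}
By \eqref{emb}, $\|KW\|_Y\le Cn^{-1/2}\|W\|_X$. So for large $n$, invertibility and the bound \eqref{res} with $a=0$ follow from Proposition \ref{pro:flat}.

The operator $K$ is compact, because $U_s'$ and $U_s''$ decay. For bounded $n$ it is therefore enough to prove the estimate. Suppose that it fails. Then there are $\e_j\to0$, $(\lambda_j,k_j)\to(\lambda,k)\in\Sigma$ and $W_j\in X_0$ with $\|W_j\|_X=1$ and $\|LW_j\|_Y\to0$. Along a subsequence, $W_j$ converges weakly-$*$ in $L^\infty$, and $(P_j,\zeta_j)$ converges locally uniformly. The viscous terms tend to zero in the sense of distributions. The limit is a bounded solution of $L^0W=0$ with $\zeta(0)=0$, so it vanishes, since $\Sigma\cap\mathfrak E=\emptyset$. As $\zeta_j'$ is bounded and $\omega\to0$, it follows that $\|KW_j\|_Y\to0$. This contradicts Proposition \ref{pro:flat}.

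Since $\|e^{a\eta}Le^{-a\eta}-L\|_{X\to Y}\le Ca$, the weighted bound follows for small $a$. We take $a$ smaller than the decay rate of $W_*$. Finally, along any sequence $\e_j\to0$, $\lambda_j\to\lambda\in\Gamma$, the same compactness argument shows that a limit of $W^{\e_j}(\lambda_j)-W_*$ solves $L^0W=0$, $\zeta(0)=0$. Hence it vanishes.
\end{proof}

\section{The nonlinear system}

We treat the two parts of Theorem \ref{thm:main} together. Let $z=(z_0,z')=(\e t,\e x)$ be the slow variables, restricted to a small cube $\mathcal C=\{|z|_\infty\le\ell_1\}$. For the parallel layer nothing depends on $z$, and this restriction is dropped.

We first express the laminar flow in the coordinates of section 4. Let $\Phi(z,\eta)$ solve
\[
\pa_{z_0}\Phi+u^B(z,\Phi)\cdot\nabla_{z'}\Phi=v^B(z,\Phi),\qquad\Phi|_{z_0=0}=\eta .
\]
By the method of characteristics, $\Phi$ is holomorphic for small $z$ and $\eta\in S_{\ell_0/2}$. Moreover $\Phi-\eta=O(|z_0|)$ and $\Phi(z,0)=0$. Put
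\[
W_B=\Big(\log\frac{\rho^B(z,\Phi)}{\rho_s},\ u^B(z,\Phi)-U_se_1,\ \log\frac{\theta^B(z,\Phi)}{T_s},\ \Phi-\eta\Big).
\]
Then $W_B(\e t,\e x,\eta)$ satisfies \eqref{BC} and $\mathcal E(W_B)=0$. On a fixed complex neighborhood of $\{0\}\times\R_+$, the function $W_B$ is holomorphic and of size $O(|z|)+o(1)$ as $\e\to0$. For the parallel layer, $W_B=0$.

\subsection{Functional spaces}

Fix $\beta>1$, and let $0<\varrho\le1$ and $\frac12\le\vartheta\le1$. For each norm $E$ of section 4, let $\mathbf E=\mathbf E_{\varrho,\vartheta}$ be the space of formal series
\[
f=\sum_{(\lambda,k)\in\Sigma}f_{\lambda,k}(z,\eta)e^{\lambda t+\ii k\cdot x},
\]
with countably many nonzero terms, for which
\[
\|f\|_{\mathbf E}=\sum_{(\lambda,k)}\sum_\alpha e^{\vartheta n}\frac{\varrho^{|\alpha|}}{(\alpha!)^\beta}\sup_{z\in\mathcal C}\|e^{a\eta}\pa_z^\alpha f_{\lambda,k}\|_E<\infty .
\]
We obtain $\mathbf E^+$ by adding a term of frequency zero, normed in the same way with $n=1$, $k=0$ and $a=0$. A series is evaluated by putting $z=(\e t,\e x)$. For $f\in\mathbf A$ and $t\le0$, this gives
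\begin{equation}\label{eval}
|f|\le\|f\|_{\mathbf A}\,e^{\sigma t/2-a\eta}.
\end{equation}
Accordingly, $\pa_{t,x}$ acts on series as $(\lambda,\ii k)+\e\pa_z$. From the inequality $\sup_l(l+1)^\beta(\varrho'/\varrho)^l\le C(1-\varrho'/\varrho)^{-\beta}$, we get
\begin{equation}\label{Cauchy}
\|\pa_zf\|_{\varrho'}\le C\varrho^{-1}(1-\varrho'/\varrho)^{-\beta}\|f\|_{\varrho},\qquad\varrho'<\varrho .
\end{equation}

The expression $\mathcal E(W)$ involves at most three derivatives in $z$. We regard it as a function of the jet $\underline W=((\e\pa_z)^\alpha W)_{|\alpha|\le3}$, whose entries we treat as independent variables.

\begin{lemma}\label{lem:nl}
Let $\varrho$ be small. The map $\underline W\mapsto\mathcal E$ is holomorphic and bounded from a ball of jets with entries in $\mathbf X^+$ into $\mathbf Y^+$. The radius and the bound are independent of $\e,\varrho,\vartheta$. On $\mathbf X$, its derivative at $0$ with respect to the entry $W$ is $L+O(\sqrt\e)$.
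\end{lemma}

\begin{proof}
The set $\Sigma$ is stable under addition. The quantity $n$ is additive, $|k|$ is subadditive, $n_\e$ is subadditive up to a factor $2$, and $\omega$ decreases with $n$. By the Leibniz rule, $\mathbf A^+,\mathbf H^+,\mathbf G^+,\mathbf V^+$ are therefore Banach algebras with uniform constants. In $\mathbf V^+$, the cross term $\e f'g'$ is bounded by means of $\sqrt\e\|f'\|\le C\|f\|_V$. Analytic functions of small elements of these algebras are defined by their Taylor series. This applies to $J^{-1}$, $e^r$, $e^s$, $\mu,\tilde\mu,\kappa$, and to the forces evaluated at $\eta+\zeta$. In the rest of the proof we omit the superscript $+$.

Let $W\in\mathbf X$. Then $u,s,\pa_t\zeta,\nabla_x\zeta\in\mathbf V$, and so $v=D\zeta\in\mathbf V$. The functions $r,\zeta'$ and their first derivatives in $(t,x)$ belong to $\mathbf G$. By \eqref{emb}, so do $u$ and $\nabla_xu$. Hence $\mathfrak d$ and $\mathcal E_1$ belong to $\mathbf G$.

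The terms $D(u,v)$, $Ds$, $\nabla_x(r+s)$ and $(r+s)'$ belong to $\mathbf A$. This takes care of the inviscid terms of $\mathcal E_2$ and $\mathcal E_3$.

Let $\pa$ denote a derivative in $(x,\eta)$. Each viscous term is an analytic function of $(s,\nabla_x\zeta,\zeta')$ multiplied by
\[
\e\pa^2w\qquad\text{or}\qquad(\sqrt\e\,\pa w_1)(\sqrt\e\,\pa w),
\]
where $w$ is a component of $(\bu,\theta)$ and $w_1$ is a component of $(\bu,\theta,\nabla_x\zeta,\zeta')$. By \eqref{emb}, $w\in\mathbf V$ and $w_1\in\mathbf H$. So these terms belong to $\mathbf A$. Terms containing $\e\pa_z$ have the same form in the other entries of the jet.

Finally, consider the terms of the linearization that are not in $L$. They come from the forces, or from viscous terms in which a derivative falls on the profile. Each of them is $\e$ times a bounded function times one of $\zeta$, $s$, $\pa\zeta$, $\pa\bw$, $\pa s$, $\pa^2\zeta$. Its norm in $\mathbf A$ is thus at most $C\sqrt\e\|W\|_{\mathbf X}$.
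\end{proof}

We write
\[
\mathcal E(W_B+W)-\mathcal E(W_B)=LW+\mathcal Q(\underline W).
\]
Then $\mathcal Q$ maps small jets with entries in $\mathbf X$ into $\mathbf Y$, and $\mathcal Q(0)=0$. By Lemma \ref{lem:nl} and Cauchy's estimates,
\begin{equation}\label{DQ}
\|D\mathcal Q(\underline W)\underline{\dot W}\|_{\mathbf Y}\le C\big(\sqrt\e+\|\underline W_B\|+\|\underline W\|\big)\|\dot W\|_{\mathbf X}+C\sum_{1\le|\alpha|\le3}\|(\e\pa_z)^\alpha\dot W\|_{\mathbf X}.
\end{equation}

\subsection{The iteration}

Let $\delta>0$ be small. Choose $\ell_1$, and then $\varrho$, so small that $\|\underline W_B\|\le\delta$ for small $\e$. Let $\chi(z')$ be a cutoff of Gevrey class $\beta$, equal to $1$ near $0$ and supported inside the cube. After decreasing $\varrho$, its Gevrey norm is at most $2$. For the parallel layer we take $\chi=1$. We denote by $\cU^B$ the laminar flow in the present variables.

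\begin{proposition}\label{pro:app}
There is $c_0>0$ such that the following holds for small $\delta$ and then for small $\e$. Let $N\ge3$ be an integer. For the parallel layer $N$ is arbitrary. In general we assume that $\e N^\beta$ is small, depending on $\delta$. Then there is a smooth real field $\cU^a$, defined for $t\le0$ and $(\e t,\e x)\in\mathcal C$, which satisfies the conditions on $y=0$ and has the following properties.
\begin{enumerate}
\item It solves the system, with the forces of $\cU^B$, up to an error bounded by $C2^{-N}$.
\item It equals $\cU^B$ when $\e x\notin\operatorname{supp}\chi$, and
\begin{gather*}
|\cU^a-\cU^B|\le C\delta,\qquad|\pa_{t,x,y}\cU^a|\le C(1+\e^{-1/2}e^{\sigma t/2}),\\
|\pa^j_{t,x,y}(\cU^a-\cU^B)|\le C_j\e^{-C_j}e^{\sigma t/2-ay}.
\end{gather*}
\item At $t=0$, we have $|v^a|\ge c_0\delta$ on a subset of a fixed ball with measure at least $c_0$, and $u_1^a\le-c_0\delta$ at some point of this ball.
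\end{enumerate}
All constants are independent of $N$ and $\e$. The constant in $|\cU^a-\cU^B|\le C\delta$ is also independent of $\delta$. For the parallel layer, $\cU^a$ is a $2\pi$-periodic function of $k_*\cdot x$.
\end{proposition}

\begin{proof}
\textbf{Step 1. The source.}
Let $\lambda_j=\lambda_*+\ell_2e^{2\pi\ii j/N}$, and define
\[
\mathcal S=\frac{\delta\chi}N\sum_{j=1}^NL^0(\lambda_j,k_*)W_*\,e^{\lambda_jt+\ii k_*\cdot x}+\mathrm{c.c.}
\]
Then $\|\mathcal S\|_{\mathbf Y}\le C\delta$. As a function, however, $\mathcal S$ is much smaller. Indeed, $L^0(\lambda,k_*)W_*$ is a quadratic polynomial in $\lambda$ that vanishes at $\lambda_*$. For $l=1,2$ and $t\le0$,
\[
\Big|\frac1N\sum_{j}(\lambda_j-\lambda_*)^le^{\lambda_jt}\Big|\le\ell_2^l\,e^{\sigma t}\sum_{q\ge N-2}\frac{|\ell_2t|^q}{q!}\le C2^{-N}e^{\sigma t+2\ell_2|t|}.
\]
Since $\ell_2\le\sigma/4$, we obtain
\begin{equation}\label{Ssmall}
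|\mathcal S|\le C2^{-N}\qquad\text{for }t\le0 .
\end{equation}

\smallskip\noindent\textbf{Step 2. Contraction.}
By Proposition \ref{pro:L}, $L^{-1}$ is bounded from $\mathbf Y$ to $\mathbf X_0$. Define
\begin{equation}\label{Picard}
W_0=0,\qquad W_{i+1}=L^{-1}\big(\mathcal S-\mathcal Q(\underline W_i)\big),\qquad0\le i\le N .
\end{equation}
We measure $W_i$ with $\vartheta=1$ and radius $\varrho_i=\varrho(1-\frac i{4N})$. By \eqref{Cauchy}, the operator $\e\pa_z$ has norm at most $C\e N^\beta/\varrho$ from radius $\varrho_i$ to radius $\varrho_{i+1}$, and the same holds on each third of this gap. We require this quantity and $\sqrt\e$ to be at most $\delta$. Then \eqref{DQ} gives, by induction,
\[
\|W_i\|_{\varrho_i}\le C\delta,\qquad\|W_{i+1}-W_i\|_{\varrho_{i+1}}\le C\delta\,\|W_i-W_{i-1}\|_{\varrho_i}.
\]
We fix $\delta$ so that the last factor $C\delta$ is at most $\frac12$. It follows that
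\begin{equation}\label{WN}
\|W_N-W_1\|_{\varrho_N}\le C\delta^2,\qquad\mathcal E(W_B+W_N)=\mathcal S-L(W_{N+1}-W_N),
\end{equation}
and the last term has norm at most $C2^{-N}$ in $\mathbf Y$. By \eqref{eval} and \eqref{Ssmall}, $|\mathcal E(W_B+W_N)|\le C2^{-N}$ for $t\le0$. The iterates are real and satisfy \eqref{BC}. They vanish outside $\operatorname{supp}\chi$, because all the operations are local in $z$.

\smallskip\noindent\textbf{Step 3. Normal regularity.}
Let $\vartheta_j=\frac12+2^{-j-1}$ and $W_i^{(j)}=(\e\pa_\eta)^jW_i$. We claim that
\begin{equation}\label{normal}
\|W_i^{(j)}\|_{\mathbf X_{\varrho_i,\vartheta_j}}\le C_j,\qquad\text{uniformly in }i,N,\e .
\end{equation}
We argue by induction on $j$, the case $j=0$ being Step 2. At each frequency, the system \eqref{L} can be solved for $u'',s'',\zeta'',r'$. So the coefficients of $W_{i+1}$ are as smooth in $\eta$ as the data permit, and we may differentiate \eqref{Picard}.

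The profile, the forces and $W_B$ are holomorphic in a strip in $\eta$. Lemma \ref{lem:nl} therefore remains valid, with holomorphic dependence, when they are translated in $\eta$ by a small complex number. By the chain rule and Cauchy's estimates,
\[
LW_{i+1}^{(j)}=-D\mathcal Q(\underline W_i)\underline W_i^{(j)}+R_{i,j},
\]
where $R_{i,j}$ involves only $\mathcal S$ and derivatives of $W_i,W_{i+1}$ of order less than $j$. It is bounded in $\mathbf Y$ by the induction hypothesis.

The boundary values of $W_{i+1}^{(j)}$ in \eqref{BC} are the values at $0$ of $\e u'$, $\e\zeta'$, $\e s''$ for $W_{i+1}^{(j-1)}$. They are bounded by the $X$ norm of $W_{i+1}^{(j-1)}$. We remove them by subtracting multiples of $e^{-\eta}$. This costs a factor $Cn^3$, which is absorbed by passing from $\vartheta_{j-1}$ to $\vartheta_j$. Thus \eqref{res} and \eqref{DQ} give
\[
\|W_{i+1}^{(j)}\|\le\tfrac12\|W_i^{(j)}\|+C_j,
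\]
with the same smallness condition on $\delta$ as in Step 2. This proves \eqref{normal}.

\smallskip\noindent\textbf{Step 4. Eulerian variables.}
The map $\eta\mapsto y=\eta+\zeta_B+\zeta_N$ is a diffeomorphism of $\R_+$, with $y-\eta$ and its first derivatives of size $O(\delta)$. Let $\cU^a$ be the field corresponding to $W_B+W_N$. Property (1) was proved in Step 2.

The components $r,u,v,s$ of the perturbation are bounded in $\mathbf H$, and their derivatives in $(t,x)$ are bounded in $\mathbf A$. This gives the first two bounds in (2). The third follows from \eqref{normal} and \eqref{eval}, since the weight $e^{n/2}$ controls all powers of $\lambda$ and $k$.

To prove (3), note that
\[
W_1=\frac{\delta\chi}N\sum_jW^\e(\lambda_j)e^{\lambda_jt+\ii k_*\cdot x}+\mathrm{c.c.}
\]
At $t=0$ and for bounded $x$, we have $\chi=1$ and $W_B=o(1)$. Let $v_*=(\lambda_*+\ii k_{*1}U_s)\zeta_*$, which is not identically zero. By Proposition \ref{pro:L} and \eqref{WN},
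\[
v^a=2\delta\Re\big(v_*(\eta)e^{\ii k_*\cdot x}\big)+O(\delta^2)+o(1)
\]
for bounded $(x,\eta)$, uniformly in $N$. This gives the first claim in (3). In the same way,
\[
\delta^{-2}\int_0^{\delta^2}u_1^a\,d\eta=2\delta\Re\big(u_{*1}(0)e^{\ii k_*\cdot x}\big)+O(\delta^2)+o(1),
\]
because $U_s(0)=0$. We have $u_{*1}(0)=-\ii k_{*1}P_*(0)/(\rho_s(0)\lambda_*)$. This is nonzero, since $k_{*1}\neq0$ and since $P_*(0)$, $\zeta_*(0)$ cannot both vanish. A suitable choice of $x$ gives the second claim.
\end{proof}

\section{Proof of the nonlinear instability}

\subsection{The parallel layer}

Fix a small $\e$ and let $N\to\infty$ in Proposition \ref{pro:app}. By (2), a subsequence of the fields $\cU^a$ converges locally uniformly with all derivatives. By (1), the limit is an exact solution. The bounds in (2) and the lower bounds on $\sup|v|$ and $\sup(-u_1)$ in (3) pass to the limit. Returning to the original variables, we obtain Theorem \ref{thm:main}(1), with $\sigma_0=\sigma/2$ and any $\delta_0\le c_0\delta$.

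\subsection{The general layer}

Choose $b'$ with $\max(b,\frac14)<b'<\frac12$, and $\beta>1$ with $2b'\beta<1$. Put
\[
N=\lceil\e^{-2b'}\rceil,\qquad T=c_1N,\qquad T_\nu=\e T,
\]
where $c_1>0$ will be chosen small. Then
\[
\e N^\beta\to0,\qquad T_\nu\to0,\qquad\e^{-1/2}\ll N\ll\e^{-1}.
\]
Let $\cU_{in}=\cU^a(-T)$, extended by the laminar flow outside the cube. By Proposition \ref{pro:app}(2), its distance to the laminar flow in $H^j(\Omega)$ is at most $C_j\e^{-C_j}e^{-\sigma T/2}$. For small $\nu$, this is less than $\exp(-\nu^{-b})$.

Let $\delta_0=\min(c_0,1)\delta/4$. Suppose that $\cU=(\rho,\bu,\theta)$ is a strong solution with datum $\cU_{in}$, and that $|\cU-\cU^B|<\delta_0$ for $-T\le t\le0$. Write $\cU^a=(\bar\rho,\bar\bu,\bar\theta)$, and set
\[
\varphi=\log(\rho/\bar\rho),\qquad\bw=\bu-\bar\bu,\qquad\tilde\theta=\theta-\bar\theta,\qquad Z=(\varphi,\bw,\tilde\theta).
\]
Then $|Z|\le C\delta$ and $Z(-T)=0$. Let $M(t)=C(1+\e^{-1/2}e^{\sigma t/2})$ be the bound on the first derivatives of $\cU^a$. Note that
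\begin{equation}\label{M}
\e M^2\le C,\qquad\int_{-T}^0M\,dt\le C(T+\e^{-1/2}).
\end{equation}

With $D=\pa_t+\bu\cdot\nabla$, subtraction of the equations gives
\begin{align*}
&D\varphi+\dv\bw=\mathcal R_1,\\
&\rho D\bw+\nabla(p-\bar p)=\e\dv(\mathbb S-\bar{\mathbb S})+\mathcal R_2,\\
&c_v\rho D\tilde\theta+p\dv\bw=\e\dv(\kappa\nabla\theta-\bar\kappa\nabla\bar\theta)+\e(\mathbb S:\nabla\bu-\bar{\mathbb S}:\nabla\bar\bu)+\mathcal R_3,
\end{align*}
where $|\mathcal R_i|\le C(M|Z|+2^{-N})$. Define the relative entropy
\[
\mathcal H=\rho\Big(\frac{|\bw|^2}2+p_s\bar\theta\,(\varphi-1+e^{-\varphi})+c_v\big(\tilde\theta-\bar\theta\log(\theta/\bar\theta)\big)\Big)\sim|Z|^2 .
\]
Multiply the three equations by $p_s\bar\theta(\rho-\bar\rho)$, $\bw$ and $\tilde\theta/\theta$, respectively. Since $p-\bar p=p_s\bar\theta(\rho-\bar\rho)+p_s\rho\tilde\theta$, the first order terms form an exact divergence, and we get
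\begin{align*}
\pa_t\mathcal H&+\dv\big(\mathcal H\bu+(p-\bar p)\bw\big)=\e\bw\cdot\dv(\mathbb S-\bar{\mathbb S})\\
&+\e\frac{\tilde\theta}\theta\Big(\dv(\kappa\nabla\theta-\bar\kappa\nabla\bar\theta)+\mathbb S:\nabla\bu-\bar{\mathbb S}:\nabla\bar\bu\Big)+O\big(M|Z|^2+4^{-N}\big).
\end{align*}

Let $\psi$ be the product of $\exp(-(1+|x|^2+y^2)^{1/2})$ and a cutoff that is supported in $|(x,y)|<\ell_1/\e$ and equal to one on half of this ball. Then $|\nabla\psi|\le\psi+Ce^{-c/\e}$. We multiply the last identity by $\psi^2$ and integrate by parts. There are no boundary terms.

The viscous terms are estimated as follows. We have
\begin{align*}
\mathbb S-\bar{\mathbb S}&=\mu(\bar\theta)(\nabla\bw+\nabla\bw^T)+\tilde\mu(\bar\theta)\dv\bw\,I+O(\delta|\nabla\bw|+M|Z|),\\
\kappa\nabla\theta-\bar\kappa\nabla\bar\theta&=\kappa\nabla\tilde\theta+O(M|Z|),\qquad\nabla(\tilde\theta/\theta)=\bar\theta\theta^{-2}\nabla\tilde\theta+O(M|Z|),
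\end{align*}
and
\[
|\tilde\theta|\,\big|\mathbb S:\nabla\bu-\bar{\mathbb S}:\nabla\bar\bu\big|\le C\big(\delta|\nabla\bw|^2+M|Z||\nabla\bw|+M^2|Z|^2\big).
\]
Moreover, $\nabla\bw^T:\nabla\bw-(\dv\bw)^2=\dv(\bw\cdot\nabla\bw-\bw\dv\bw)$ and $\mu+\tilde\mu\ge0$. Hence, if $\delta$ was chosen small enough, the viscous terms contribute at most
\[
-c\e\int\psi^2|\nabla(\bw,\tilde\theta)|^2+C\e\int(M^2\psi^2+|\nabla\psi|^2)|Z|^2 .
\]
In view of \eqref{M}, the quantity $E(t)=\int\psi^2\mathcal H$ satisfies
\[
E'\le CME+C(4^{-N}+e^{-c/\e}),\qquad E(-T)=0 .
\]
By Gronwall's lemma,
\[
E(0)\le Ce^{C(c_1N+\e^{-1/2})}\big(4^{-N}+e^{-c/\e}\big).
\]
We fix $c_1$ so that $Cc_1<1$. Then $E(0)\to0$ as $\e\to0$.

On the other hand, the normal velocity of the laminar flow is $O(\e)$, so $|v(0)|\le\delta_0+O(\e)$. By Proposition \ref{pro:app}(3), $|v(0)-v^a(0)|\ge c_0\delta/2$ on a subset of a fixed ball with measure at least $c_0$. Thus $E(0)$ is bounded below independently of $\e$. This contradiction proves Theorem \ref{thm:main}(2). \qed

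\appendix

\section{Analyticity of the Blasius layer}

We use the classical facts that $f''>0$ and that $f=\xi-\xi_1+\phi$, where $\xi_1$ is a constant and $\phi$ decays faster than any exponential. From $f''=f''(0)\exp(-\frac12\int_0^\xi f)$ we obtain
\[
\phi(\xi)=C\int_0^\infty\tau\exp\Big(-\frac{(\xi+\tau-\xi_1)^2}4+\frac12\int_0^\infty\phi(\xi+\tau+\tau')\,d\tau'\Big)d\tau .
\]
For large $\xi_2$, the right side is a contraction on the set of holomorphic functions on $\{|\arg(\xi-\xi_2)|<\pi/8\}$ that satisfy $|\phi|\le e^{-\Re\xi}$. It is also a contraction on the corresponding set of continuous functions on $(\xi_2,\infty)$. Hence $f$ extends to this sector. Since $f$ is analytic near every point of $[0,\infty)$, it is holomorphic on a convex region
\[
\mathcal D_\ell=\{\Re\xi>-\ell,\ |\Im\xi|<\ell(1+\Re\xi)\}.
\]
There $f''=\exp(-\xi^2/4+O(1+|\xi|))$.

Integrating along rays in \eqref{Theta}, we find that $\Theta-1$, like $f'-1$ and $\phi$, is $O(e^{-c|\xi|^2})$ on $\mathcal D_\ell$. For small $\ell$ we have $\Re\Theta\ge\frac12$. So $Y(\xi)=\int_0^\xi\Theta$ is injective, $Y-\xi$ is bounded, and the inverse function is holomorphic on some $\mathcal D_{\ell'}$. This proves \eqref{SA}. The function
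\[
Yf'-\Theta f=(f'-1)Y-(\Theta-1)f+(Y-f)
\]
is bounded as well.

If $\ell_0$ is small, then $Y/\sqrt{1+x_1}\in\mathcal D_{\ell'}$ for all $Y\in S_{\ell_0}$ and complex $|x_1|<\ell_0$. Thus the fields in \eqref{Blasius} are holomorphic and bounded as required. They satisfy the continuity equation exactly, and the pressure is constant. The forces in \eqref{NSF} consist of the terms neglected in the Prandtl system. By Cauchy's estimates, they are holomorphic and $O(\sqrt\nu)$ on a smaller domain. Hence \eqref{Blasius} is a Prandtl layer.

\end{document}
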